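\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{itheorem}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{iremark}[itheorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\renewcommand{\O}{\mathcal O}
\newcommand{\D}{\mathcal D}
\newcommand{\gs}{\mathfrak S}
\newcommand{\gt}{\mathfrak t}
\newcommand{\gm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dlog}{dlog}

\begin{document}

\title[An exact formula for ramification]{An exact formula for the ramification of $p^n$-torsion semi-stable representations}
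\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11S15, 11F80, 14F30}

\begin{abstract}
Let $K$ be a $p$-adic field and $T$ a quotient, killed by $p^n$, of two stable lattices in a semi-stable representation of $G_K$ with Hodge--Tate weights in $\{0,\ldots,r\}$. Beyond an explicit index, logarithmic in $r$, we compute the vectors of $T$ fixed by each upper ramification group in terms of the Hodge--Tate decomposition. There is no restriction on $p$, on $r$ or on the ramification of $K$. The formula already applies modulo $p$, where its range is the best one that does not depend on $K$. The optimal bounds for the ramification and for the different follow.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $k$ be a perfect field of characteristic $p>0$, and let $K$ be totally ramified of degree $e$ over $K_0=W(k)[1/p]$. Write $G=\gal(\bar K/K)$, and normalize the valuation of the completion $C$ of $\bar K$ by $v(p)=1$. For $x>0$, let $G^x$ be the upper ramification group of index $ex$ in the numbering of \cite{Ser}. It is the group $G^{(1+ex)}$ of \cite{Fo2} and \cite{CL}. For a finite $G$-module $T$, let $m(T)\geq0$ be the number such that $G^x$ acts trivially on $T$ exactly when $x>m(T)$. For a finite extension $L$ of $K_0$ with uniformizer $\pi_L$, put $\partial_L=v(\D_{L/K_0})+v(\pi_L)$, where $\D$ denotes the different.

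Fix integers $n,r\geq1$ and a semi-stable representation $V$ of $G$ with Hodge--Tate weights in $\{0,\ldots,r\}$. Let $\Lambda'\subset\Lambda$ be $G$-stable lattices of $V$ such that $p^n$ kills $T=\Lambda/\Lambda'$. Sen's operator $\Theta$ is the endomorphism of $C\otimes V$ that acts by $i$ on the Hodge--Tate summand of weight $i$. Let $v_{\Lambda'}$ be the valuation on $C\otimes V$ with unit ball $\O_C\otimes\Lambda'$, and set
$$\sigma(\Lambda,\Lambda')=-\partial_K-\min_{t\in\Lambda}v_{\Lambda'}(\Theta t).$$
Put $\eps=0$; if $V$ is crystalline, we also allow $\eps=1/e$. Finally, define $s$ by $p^s\leq r<p^{s+1}$, and set
$$c=s+\frac r{p^s(p-1)},\qquad c_\eps=\max(c-\eps,0).$$
Our main result is the following.

\begin{itheorem}\label{A}
Assume that $x>c_\eps+n-1$, or that $p$ is odd and $x>c_\eps+2+\frac1{p-2}$. Then
$$T^{G^x}=\{t\in\Lambda \mid v_{\Lambda'}(\Theta t)>-x-\partial_K\}/\Lambda'.$$
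In particular $m(T)=\sigma(\Lambda,\Lambda')$ as soon as either side exceeds one of these thresholds.
\end{itheorem}

\begin{iremark}\label{range}
For $n=1$ and $\eps=0$, the threshold $c$ cannot be lowered if $r=p^s$, and it can never be lowered by more than $1/(ep^{s+1})$. It is thus the best constant independent of $K$. One might hope that $c$ works for every $n$. This is false for $n=2$ (Proposition \ref{counter}). For $n\geq2$ we do not determine the best threshold exactly.
\end{iremark}

The same analysis gives the largest possible ramification. Let $L$ be the splitting field of $T$ and $v_K=ev$.

\begin{itheorem}\label{B}
With the above notations:
\begin{enumerate}
\item $G^{(\mu)}$ acts trivially on $T$ for $\mu>1+e(n+c)$, and even for $\mu>1+e(n+c)-p^{-s-1}$ if $r\neq p^s$;
\item $v_K(\D_{L/K})<1+e(n+c)-p^{-s-1}$;
\item if $V$ is crystalline, $G^{(\mu)}$ acts trivially for $\mu>e(n+c)$, and $v_K(\D_{L/K})<e(n+c)$.
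\end{enumerate}
The constants in \textup{(1)} and \textup{(2)} are optimal for every $K$, $n$ and $r$.
\end{itheorem}

Earlier work on these representations gives upper bounds. Fontaine treated finite flat group schemes in \cite{Fo2}, where he predicted the bound $e(n+\frac r{p-1})$ in the case of good reduction. Fontaine \cite{Fo3} and Abrashkin \cite{Ab1,Ab2} proved it for crystalline $V$ when $e=1$ and $r<p-1$. After work of Breuil (see \cite{BM}), Hattori \cite{Ha} treated semi-stable $V$ with $r<p-1$. His bound for $r>1$ is that of (1) with $p^{-n}$ in place of $p^{-1}$. For odd $p$ and all $r$, Caruso and Liu \cite{CL} obtained $1+e(n+\alpha+\max(\beta,\frac1{p-1}))$, where $\frac{nr}{p-1}=p^\alpha\beta$ with $\alpha\in\mathbb N$ and $\frac1p<\beta\leq1$, together with a similar bound for the different. They conjectured that $nr$ may be replaced by $r$, and Caruso \cite{Car} proved the part of this conjecture concerning $G^{(\mu)}$. \v Coupek \cite{Co} improved the bound for crystalline $V$ when $e=n=1$. Since $c=\min_{j\geq0}(j+\frac r{p^j(p-1)})$, Theorem \ref{B} contains both parts of the conjecture of Caruso and Liu, as well as Fontaine's bound for quotients of crystalline lattices.

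Theorem \ref{A} replaces these inequalities by an equality for each individual $T$. It can be seen as a version at finite level of two theorems of Sen: the ramification and Lie filtrations of a $p$-adic Lie extension agree up to a bounded shift \cite{Se1}, and $\Theta$ determines the Lie algebra of the image of inertia \cite{Se2}. Those theorems say nothing about a representation killed by $p$, which is the main case here.

\medskip

Here is the plan of the article. In section 2 we restrict $T$ to the Galois group $G_\infty$ of a field of norms, as Caruso does in \cite{Car}, and compute its ramification from the derivative of the period matrix of a Kisin module. Abrashkin \cite{Ab3} has already related ramification to the connection on an \'etale $\varphi$-module, by another method and under a condition on the image of Galois. In section 3 we return to $G$ and obtain a statement that does not involve $\Theta$:

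\begin{itheorem}[see Proposition \ref{period}]
If $m(\Lambda/p\Lambda)>c_\eps$, then $m(\Lambda/p^n\Lambda)=m(\Lambda/p\Lambda)+n-1$ for all $n\geq1$. Otherwise, for instance if $\Lambda/p\Lambda$ is semi-simple, $m(\Lambda/p^n\Lambda)\leq c_\eps+n-1$ for all $n\geq1$.
\end{itheorem}

This periodicity moves the problem to large $n$, where we solve it with Fontaine's module of differentials. Section 4 contains the proofs of Theorem \ref{A} and of the bounds of Theorem \ref{B}. Section 5 deals with optimality.

\subsubsection*{Conventions}
We put $\delta=\frac1{p-1}$. The action of $G$ on $V$ is denoted by $\rho$, and the cyclotomic character $\chi$ has weight $1$. We fix a compatible system $(\zeta_{p^j})$ of primitive roots of unity. The valuation of a matrix is the least valuation of its entries, and a bar denotes reduction modulo $p$.

None of our invariants changes when $K$ is replaced by the completion of its maximal unramified extension. So \emph{we assume $k$ algebraically closed}, except when constructing examples.

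For a finite extension $L/K$ we define $G_L^x$ and $m_L$ as above, with $e_L$ in place of $e$. We recall Herbrand's theorem in the following form (\cite[Chap.~IV]{Ser}, \cite[Appendice]{De}). The $G^x$-orbit of $\pi_L$ consists of the conjugates $\pi'$ with $v(\pi'-\pi_L)\geq\varrho$, where
\begin{equation}\label{herbrand}
\sum_{\pi'}\min\big(\varrho,v(\pi'-\pi_L)\big)=x+\tfrac1e .
\end{equation}
This also holds for separable extensions in characteristic $p$. Moreover, if $x_0>0$ and $G^x\subset G_L$ for all $x>x_0$, then
\begin{equation}\label{shift}
\partial_L-\partial_K<x_0\qquad\text{and}\qquad G^x=G_L^{x-\partial_L+\partial_K}\quad(x>x_0).
\end{equation}

\section{$G_\infty$-ramification of a Kisin module}

In this section we compute the last ramification break of some quotients of $\Lambda$ over a field of norms.

\subsection{Two towers and their Kisin modules}

Let $\pi$ be a uniformizer of $K$. Put $z=\pi$ if $\eps=0$, and $z=1+\pi$ if $\eps=1/e$. Choose compatible $p^j$-th roots $z_j$ of $z$, and set $G_j=\gal(\bar K/K(z_j))$ and $G_\infty=\bigcap G_j$. The field $K(z_j)$ has degree $p^j$ over $K$, with uniformizer $z_j$, resp.\ $z_j-1$. Define
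$$h(\lambda)=\min_{j\geq0}\,(j+\lambda/p^j).$$
The minimum is reached at $j$ when $p^j\delta\leq\lambda\leq p^{j+1}\delta$, and at $0$ when $\lambda\leq p\delta$. Thus $h(r\delta)=c$, and $h(p\lambda)=h(\lambda)+1$ for $\lambda\geq\delta$.

For $i$ large, $\sum_{\zeta\in\mu_{p^i}}\min(\lambda/p^i,v(\zeta-1))=h(\lambda)$. So if $x+\eps=h(\lambda)$, formula \eqref{herbrand} shows that the $G^x$-orbit of $z_i$ consists of the $\zeta z_i$ with $v(\zeta-1)\geq\lambda/p^i$. Hence
\begin{equation}\label{orbit}
G^xG_\infty=G_{j-1},\quad\text{where $j\geq1$ is minimal with }x+\eps\leq j+\delta .
\end{equation}

Let $R=\varprojlim\O_C/p$, with its usual valuation $v$, maximal ideal $\gm$ and fraction field $C^\flat$. Put $\bar u=(z_j)_j\in R$ and $u=[\bar u]\in W(R)$. Let $\gs\subset W(R)$ be $W(k)[[u]]$, resp.\ $W(k)[[u-1]]$, and let $F$ be the fraction field of $\gs/p$. A uniformizer of $F$ has valuation $1/e$, and $v(\bar u)=1/e-\eps$. By \cite[\S3]{Wi}, $G_\infty=\gal(F^{\rm sep}/F)$, and for $\lambda>\eps$ the group
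$$H^\lambda:=G_\infty\cap G^{h(\lambda)-\eps}$$
is the upper ramification group of $F$ of index $e(\lambda-\eps)$. For a finite $G_\infty$-module $T$, let $\lambda(T)\geq\eps$ be the infimum of the $\lambda>\eps$ such that $H^\lambda$ acts trivially.

Let $E\in\gs$ be the minimal polynomial of $\pi$ over $K_0$, evaluated at $u$, resp.\ $u-1$. The restriction of $\Lambda$ to $G_\infty$ comes from a free Kisin module of height $\leq r$ over $\gs$. For $\eps=0$ this is Kisin's theorem \cite{Ki}. For $\eps=1/e$ it is proved in \cite{CaL}; it also follows by evaluating the $F$-crystal of \cite[Theorem 5.6]{BS} on the prism $(\gs,E)$. Concretely, given a basis of $\Lambda\simeq\Z_p^d$, there are $A\in{\rm M}_d(\gs)$ and $X\in\GL_d(W(F^{\rm sep}))$ with
$$E^rA^{-1}\in{\rm M}_d(\gs),\qquad\varphi(X)=AX,\qquad g(X)=X\rho(g)\quad(g\in G_\infty).$$

Choose $\gt\in W(R)$, not divisible by $p$, with $\varphi(\gt)=E\gt$. Then $v(\bar E)=1$ and $v(\bar\gt)=\delta$. A vector $\xi$ over $W(C^\flat)$ such that $\varphi(\xi)-A\xi$ is integral is itself integral: compare valuations modulo $p$, subtract $[\bar\xi]$, divide by $p$ and repeat. The same argument applies to the rows of $\gt^rX^{-1}$, with $E^rA^{-1}$ in place of $A$. Hence
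\begin{equation}\label{integral}
X,\ \gt^rX^{-1}\in{\rm M}_d(W(R)).
\end{equation}

\subsection{Ramification groups and discs}\label{discs}

We use the description of ramification by coverings of discs, as in \cite{De} and \cite{AS}. Fix a rational $\lambda>\eps$. Let $\mathcal A$ be the Tate algebra over $C^\flat$ of the disc $v(y)\geq\lambda$, and $S$ its perfect closure, with the Gauss valuation. Let $\iota:F\to\mathcal A$ be the continuous $k$-algebra map with $\iota(\bar u)=\bar u(1+y)$.

Let $N/F$ be a finite Galois extension with uniformizer $\varpi$, and write $\bar u=f(\varpi)$ with $f\in k[[Z]]$. Then $f(Z)-\bar u$ is a unit of $R[[Z]]$ times $\prod_g(Z-g\varpi)$. The Galois covering $\mathcal A\otimes_{\iota,F}N$ of $\mathcal A$ is the ring of the affinoid
$$v(f(Z)-\bar u)\geq\lambda+v(\bar u)$$
in the open unit disc. This is a union of closed discs centered at the $g\varpi$. By \eqref{herbrand}, the stabilizer of the disc containing $\varpi$ is the image of $H^\lambda$ in $\gal(N/F)$.

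Let $S_N$ be the perfect closure of the Tate algebra of that disc. It is Galois over $S$, with group the image of $H^\lambda$. The map $\iota$ extends to an $H^\lambda$-equivariant map $\iota:N\to S_N$, whose value at the \emph{base point} $Z=\varpi$ is the inclusion $N\subset C^\flat$. These constructions are compatible with enlarging $N$.

For $a=\sum p^i[a_i]\in W_n(S_N)$ and $j<n$, put $v_j(a)=\min_{i\leq j}v(a_i)$. Each $v_j$ is ultrametric, and $v_j(aa')\geq\min_{i+i'=j}(v_i(a)+v_{i'}(a'))$. We call $a$ \emph{small} if $v_{n-1}(a)>0$. A small element $a$ lies in the image of $\varphi-1$, because $\sum_i\varphi^i(a)$ converges.

Finally, $\iota(u)=u(1+\eta)$ with $\eta=[1+y]-1$. Over $\Z[y]$, the ghost components of $\eta$ are $(1+y)^{p^i}-1\equiv p^iy \pmod{y^2}$. So all its Witt components are congruent to $y$ modulo $y^2$, that is
\begin{equation}\label{eta}
\eta=\sum p^i[\eta_i],\qquad\eta_i\in y^{1/p^i}+y^{2/p^i}\F_p[y^{1/p^i}].
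\end{equation}

\subsection{The modules $T_n$}

Fix a $G$-stable lattice $\Lambda_1$ with $p\Lambda\subset\Lambda_1\subset\Lambda$, and put
$$T_n=\Lambda/p^{n-1}\Lambda_1\quad(n\geq1),\qquad b=\max(r\delta,\eps).$$
Note that $b\geq\delta$ and $h(b)-\eps=c_\eps$.

\begin{prop}\label{charp}
There is a number $w$ with $b\leq w\leq pr\delta-v(\bar u)$ such that, for all $n\geq1$,
$$\max\big(\lambda(T_n),\,p^{n-1}b\big)=p^{n-1}w .$$
\end{prop}

We first define $w$. Choose the basis of $\Lambda$ so that its first vectors span $\Lambda_1/p\Lambda$. The $F^{\rm sep}$-span of the corresponding columns of $\bar X$ is Galois stable, hence defined over $F$. After multiplying $X$ on the left by an element of $\GL_d(\gs)$, we may thus assume that $\bar X$ and $\bar A$ are block upper triangular. Let $P$ be the matrix of the projection $\Lambda/p\Lambda\to T_1$. Differentiating $\varphi(\bar X)=\bar A\bar X$ gives
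$$D:=\varphi(\bar X)^{-1}\,\bar u\frac{d\bar A}{d\bar u}\,\bar X=-\bar X^{-1}\,\bar u\frac{d\bar X}{d\bar u}.$$
We put $w=\max(b,-v(PD))$. It is rational, and it satisfies the stated inequalities by \eqref{integral}.

\begin{proof}[Proof for $n=1$]
Let $X_1$, $D_1$ and $\rho_1$ be the lower right blocks of $\bar X$, $D$ and $\bar\rho$, so that $v(PD)=v(D_1)$. Let $N/F$ be the splitting field of $T_1$, with group $\Gamma$, and take $\varpi$ and $f$ as in \S\ref{discs}. Write $X_1=\mathcal X(\varpi)$, where $\mathcal X$ has entries in $k[[Z]]$. Weierstrass division gives
$$\mathcal X(Z)=X_1Q(Z)+(f(Z)-\bar u)\,\mathcal Y(Z),$$
where $\mathcal Y$ has entries in $R[[Z]]$ and $Q$ is a polynomial of degree $<|\Gamma|$. Then $Q(g\varpi)=\rho_1(g)$ for $g\in\Gamma$. Differentiating at $g\varpi$, we get
\begin{equation}\label{interp}
-D_1\rho_1(g)=\frac{\bar u\,Q'(g\varpi)}{f'(g\varpi)}+\bar u\,X_1^{-1}\mathcal Y(g\varpi).
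\end{equation}
The last term has valuation $\geq-b$ by \eqref{integral}. If $\Gamma=1$, then $Q'=0$ and $\lambda(T_1)=\eps$, and we are done. Otherwise put $\varrho=\max_{g\neq1}v(g\varpi-\varpi)$. By \eqref{herbrand}, $\lambda(T_1)=v(f'(\varpi))+\varrho-v(\bar u)$. In view of \eqref{interp}, it remains to prove that
$$\min_{g\in\Gamma}v(Q'(g\varpi))=-\varrho .$$

Each disc $v(Z-g\varpi)\geq\varrho$ contains the same number $q\geq2$ of conjugates of $\varpi$, and these have distinct reductions. Consider on this disc the Lagrange basis polynomial attached to a conjugate $\varpi'$. If $\varpi'$ lies outside the disc, its Gauss valuation is $\varrho-v(g\varpi-\varpi')>0$. If $\varpi'$ lies inside, it is integral and its reduction has degree $q-1$. Therefore $Q$ is integral on each of these discs, which gives $v(Q'(g\varpi))\geq-\varrho$.

On the disc containing $\varpi$, the reduction $\tilde Q$ of $Q$ has degree $<q$. Its entries take values in $\F_p$ at $q$ distinct points. It is not constant, because $\rho_1$ is faithful on $\Gamma$. Suppose that all the above inequalities are strict. Then $\tilde Q'$ vanishes at these $q$ points, so $\tilde Q'=0$, and each entry of $\tilde Q$ is a $p$-th power $Q_0^p$. But $Q_0$ and $Q_0^p$ take the same values at the $q$ points. Hence $Q_0=Q_0^p$ is constant, a contradiction.
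\end{proof}

\begin{proof}[Proof for $n\geq2$]
Let $t$ be rational with $t>b$ and $t\geq-v(PD)$, and put $\lambda=p^{n-1}t$. It suffices to show that $H^\lambda$ acts trivially on $T_n$ if and only if $t>-v(PD)$.

Let $N$ split $\Lambda/p^n\Lambda$, and put $Y=X^{-1}\iota(X)\in\GL_d(W_n(S_N))$. This matrix is $1$ at the base point, and
$$g(Y)=Y\rho(g)\quad(g\in H^\lambda),\qquad\varphi(Y)=(1+B)Y,$$
where $B=\varphi(X)^{-1}(\iota(A)-A)X$ has entries in $W_n(S)$.

\smallskip
\emph{Step 1: estimates for $B$.} The elements $a$ with $a\equiv1 \pmod p$ and $v_j(a)\geq-j$ for all $j$ form a multiplicative group. It contains $E/[\bar E]$ and $\gt/[\bar\gt]$. So $\varphi(\gt)^{-r}=(E\gt)^{-r}$ is the product of an element $\omega=\sum p^j[\omega_j]$ of this group and a Teichm\"uller lift of valuation $-pr\delta$. By Taylor's formula, $\iota(A)-A-u\frac{dA}{du}\eta$ is $\eta^2$ times an integral matrix. With \eqref{integral}, this gives
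$$B=\omega\,(C_1\eta+C_2\eta^2),\qquad v_{n-1}(C_1),\,v_{n-1}(C_2)\geq-pb,\qquad\bar C_1=D .$$
We have $v_i(\eta)\geq p^{n-1-i}t$, and $(p^j-1)b\geq j$ for all $j\geq0$. Three estimates follow.

First, since $n\geq2$,
$$v_{n-1}(\omega C_2\eta^2)\geq\min_{i+i'+j=n-1}\big(p^j(p^i+p^{i'})t-pb-j\big)>0 .$$
Indeed $p^i+p^{i'}>p$ if $j=0$, and $(2p^j-p)b\geq j$ if $j\geq1$.

Secondly, any matrix $C'$ with $v_{n-2}(C')\geq-pb$ satisfies
$$v_{n-2}(\omega C'\eta)\geq\min_{j\geq0}\,(p^{j+1}t-pb-j)>0 .$$
Taking $C'=C_1$, we get $v_{n-2}(B)>0$. Taking $C'=(C_1-[D])/p$, where $[D]$ is the entrywise Teichm\"uller lift, we see that $B-[D]\omega\eta$ is small.

Thirdly, if $i+j\leq n-1$ and $i\neq n-1$, then $v(\omega_j\eta_i)\geq p^{n-1-i}t-j>t$. Together with $v(PD)\geq-t$ and \eqref{eta}, this shows that $PB-p^{n-1}[PD\,y^{1/p^{n-1}}]$ is small.

Now separate the last Teichm\"uller term of each entry, and write $B=B'+p^{n-1}[B'']$. We have shown that $B'$ is small, and that
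\begin{equation}\label{lead}
PB''\equiv PD\,y^{1/p^{n-1}}
\end{equation}
modulo elements of positive valuation. Both sides of \eqref{lead} are integral.

\smallskip
\emph{Step 2: reduction to Artin--Schreier equations.} The product
$$Y'=(1+B')^{-1}\,\varphi(1+B')^{-1}\,\varphi^2(1+B')^{-1}\cdots$$
converges in $\GL_d(W_n(S))$, and $\varphi(Y')=(1+B')Y'$. The matrix $Y'-1$ is small, vanishes at $y=0$, and is block upper triangular modulo $p$. Then $Y''=Y'^{-1}Y$ satisfies
$$\varphi(Y'')=(1+p^{n-1}[D'])Y'',\qquad D'=\varphi(\bar Y')^{-1}B''\bar Y' .$$
By triangularity, \eqref{lead} also holds with $D'$ in place of $B''$.

Modulo $p^{n-1}$, the matrix $Y''$ is fixed by $\varphi$, hence constant, hence equal to $1$. So $Y''=1+p^{n-1}[\xi]$, with $\varphi(\xi)-\xi=D'$ and
$$\rho(g)\equiv1+p^{n-1}(g\xi-\xi)\pmod{p^n}\qquad(g\in H^\lambda).$$
Thus $H^\lambda$ acts trivially on $T_n$ if and only if it fixes $P\xi$. This means that the entries of $PD'$ lie in $(\varphi-1)S$.

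If $t>-v(PD)$, these entries have positive valuation, so they do lie in $(\varphi-1)S$. If $t=-v(PD)$, one of them reduces to a non-constant monomial. In the perfect closure of a polynomial ring in one variable, such a monomial is not of the form $a^p-a$. So that entry is not in $(\varphi-1)S$.
\end{proof}

\section{Torsion representations and Sen's operator}

In this section we transfer Proposition \ref{charp} to $G$, and we prove the formula $m=\sigma$ modulo large powers of $p$.

\subsection{From $G_\infty$ to $G$}

\begin{lemma}\label{exception}
Let $T$ be a finite $G$-module and $x=m(T)$. Then $h(\lambda(T))\leq x+\eps$. If the inequality is strict, then $x+\eps=j+\delta$ for an integer $j\geq1$, and the kernel of the action of $G^x$ on $T$ is that of the character $G^x\to\mu_p$, $g\mapsto g(z_j)/z_j$.
\end{lemma}

\begin{proof}
The inequality follows from the definition of $H^\lambda$. If it is strict, then $x>0$ and $G^x\cap G_\infty$ acts trivially. For $x'>x$, so does
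$$G^{x'}(G^x\cap G_\infty)=G^x\cap G^{x'}G_\infty .$$
As $G^x$ does not act trivially, $G^{x'}G_\infty\neq G^xG_\infty$ for all $x'>x$. By \eqref{orbit}, $x+\eps=j+\delta$ for some $j\geq1$. For $x'$ close to $x$, the displayed group is $G^x\cap G_j$, which has index $p$ in $G^x$.
\end{proof}

\begin{prop}\label{period}
For every $n\geq1$,
$$\max\big(m(T_n),\,c_\eps+n-1\big)=\max\big(m(T_1),\,c_\eps\big)+n-1\leq c-\eps+n .$$
\end{prop}

\begin{proof}
If Lemma \ref{exception} gives an equality for both $T_1$ and $T_n$, we apply $h$ to Proposition \ref{charp}. We reduce to this case.

Assume $\eps=1/e$. We may use any of the elements $z=1+[a]\pi$ with $a\in k^\times$. Suppose that the inequality is strict, for the same module, for $z=1+[a]\pi$ and $z'=1+[a']\pi$. The two characters of the lemma then have the same kernel, so $G^x$ fixes $z'_jz_j^{-i}$ for some integer $i$. If $a'/a\notin\F_p$, then $z'z^{-i}-1$ is a uniformizer, and this contradicts \eqref{orbit} for the tower of $z'z^{-i}$. Hence only finitely many $a$ are excluded, and $k$ is infinite.

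Assume $\eps=0$. Let $l$ be a large integer prime to $p$. Let $K'$ be a cyclic extension of degree $p$, with break $1$ in the numbering of \cite{Ser}, of the tame extension of $K$ of degree $l$. Then $G^x\subset G_{K'}$ for $x>1/(el)$, and $0<\partial_{K'}-\partial_K<1/(el)$. Let $T$ be $T_1$ or $T_n$. If $m(T)=0$, then $m_{K'}(T)=0$. Otherwise \eqref{shift} gives $m_{K'}(T)=m(T)-\partial_{K'}+\partial_K$ for $l$ large. In both cases $m_{K'}(T)$ is not of the form $j+\delta$ with $j\geq1$ when $l$ is large. So the proposition holds over $K'$. Since $c$ does not depend on the field, we conclude by letting $l$ go to infinity.
\end{proof}

Taking $\Lambda_1=p\Lambda$, we get in particular
\begin{equation}\label{bound}
m(\Lambda/p^n\Lambda)\leq c-\eps+n .
\end{equation}

\subsection{Characters and differentials}

Let $L/K$ be finite and let $\Gamma$ be a finite abelian quotient of $G_L$. Since $k$ is algebraically closed, class field theory gives (see \cite[\S3]{Se1})
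\begin{equation}\label{cft}
(\Gamma^x)^p\subset\Gamma^{px}\quad(0<x\leq\delta),\qquad(\Gamma^x)^p=\Gamma^{x+1}\quad(x>\delta).
\end{equation}

Put $\Omega=\Omega_{\O_{\bar K}/W(k)}$. By \cite[Th\'eor\`eme 1]{Fo1}, there is a linear $G$-equivariant isomorphism
$$\Omega\simeq\big(C/\{v\geq-\delta\}\big)(1),\qquad d\zeta_{p^j}/\zeta_{p^j}\mapsto p^{-j}.$$
Let $\ord(\omega)$ be the valuation of the annihilator of $\omega\in\Omega$. One has $\ord(d\pi_L)=v(\D_{L/K_0})$ by \cite[\S2]{Fo1}.

For nonzero $\xi\in\O_{\bar K}$, put $\dlog\xi=(p^j/\xi_j)\,d\xi_j$, where $\xi_j^{p^j}=\xi$ and $j$ is large. The Leibniz rule shows that this does not depend on the choices, that $\xi\dlog\xi=d\xi$, and that $\dlog$ extends to an equivariant homomorphism $\bar K^\times\to\Omega$. If $L\neq K_0$, then $\ord(\dlog\pi_L)=\partial_L$, and every element of $\dlog L^\times$ is a multiple of $\dlog\pi_L$.

We also need a weak form of Ax's theorem \cite{Ax}: if $a\in C$ and $v(ga-a)\geq j$ for all $g\in G_L$, then $v(a-a')\geq j-3$ for some $a'\in L$.

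\begin{lemma}\label{invariants}
If $\mu_{2p}\subset L$, then $\ord(\omega)\leq\partial_L+6$ for all $\omega\in\Omega^{G_L}$.
\end{lemma}

\begin{proof}
We use a trace argument in the manner of \cite{Ta}. Let $j$ be an integer with $5\leq j\leq\ord(\omega)$, and put $L'=L(\zeta_{p^j})$. As $v(\D_{L'/K_0})\geq j-1$, it suffices to show that $v(\D_{L'/L})\leq4$. We may assume $L'\neq L$.

If $a\in C$ represents $\omega$, then $v(\chi(g)g(a)/a-1)\geq j$ for $g\in G_L$. Ax's theorem gives $a'\in L'$ with $v(a'/a-1)\geq j-3$. Choose $\gamma\in G_L$ such that $\chi(\gamma)$ generates $\chi(G_L)$ topologically. The element $\log(\chi(\gamma)\gamma(a')/a')$ of $L'$ has valuation $\geq j-3$, so its trace to $L$ has valuation $\geq j-4+v(\D_{L'/L})$. But this trace is $[L':L]\log\chi(\gamma)$, which has valuation $j$.
\end{proof}

\begin{lemma}\label{kummer}
Assume $\mu_{2p^a}\subset L$ and $\xi^{p^a}\in L^\times$, with $a\geq1$. Let $x$ be the last break of the character $g\mapsto g(\xi)/\xi$ of $G_L$. If $\ord(\dlog\xi)>\partial_L+2$, then
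$$\ord(\dlog\xi)=\partial_L+x-\delta .$$
\end{lemma}

\begin{proof}
We have $\ord(\dlog\xi)\leq\partial_{L(\xi)}\leq\partial_L+x$, so $x>2$. By \eqref{cft}, the last break of $L'=L(\xi^p)$ over $L$ is $x-1$. By \eqref{shift}, the break of $L(\xi)/L'$ is $x'=x-\partial_{L'}+\partial_L$, and $x'>1$.

We now use the classical description of Kummer extensions of degree $p$. After raising $\xi$ to a power prime to $p$, we can write $\xi^p=\xi_0^p\xi_1$ with $\xi_0,\xi_1\in L'$. Here either $\xi_1$ is a uniformizer $\pi'$ and $x'=p\delta$, or $\xi_1=1+\pi'^{\,i}$ for a uniformizer $\pi'$, with $p\nmid i$ and $x'=p\delta-v(\pi'^{\,i})$. In both cases $\ord(\dlog\xi_1)=\partial_{L'}+x'-p\delta$.

This number exceeds $\partial_{L'}-1\geq0$, which bounds $\ord(p\dlog\xi_0)$. So it equals $\ord(p\dlog\xi)$. Adding $1$ gives the result.
\end{proof}

\subsection{Comparison between $m$ and $\sigma$ at high level}

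\begin{prop}\label{high}
If $\Theta\neq0$, then $m(\Lambda/p^j\Lambda')=\sigma(\Lambda,\Lambda')+j$ for all large $j$.
\end{prop}

\begin{proof}
Put $a=\lceil2j/3\rceil$, and let $L$ be the splitting field of $(\Lambda\oplus\Z_p(1))/p^a$. Below, $O(p^i)$ stands for a term of valuation at least $i$ minus a constant independent of $j$. By \eqref{bound}, $G^x\subset G_L$ for $x>a+c$, and so $\partial_L\leq a+c+\partial_K$.

The Hodge--Tate decomposition gives $U\in\GL(C\otimes V)$ with
$$\rho(g)\,g(U)=\chi(g)^\Theta\,U,\qquad\rho(g)\,g(\Theta)=\Theta\,\rho(g)\qquad(g\in G).$$
Thus $G_L$ fixes $U$ and $\Theta$ up to $O(p^a)$. By Ax's theorem, they agree up to $O(p^a)$ with elements $U_L$ and $\Theta_L$ of $L\otimes\End(V)$. Put $U'=UU_L^{-1}-1=O(p^a)$. For $g\in G_L$, the first relation becomes
$$\rho(g)-1+g(U')-U'=(\chi(g)-1)\Theta_L+O(p^{2a}).$$
So $\Theta'=\Theta_L-U'$ satisfies $\Theta'=\Theta+O(p^a)$ and
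\begin{equation}\label{cobound}
\rho(g)-1=\chi(g)\,g(\Theta')-\Theta'+O(p^{2a})\qquad(g\in G_L).
\end{equation}

Let $\ell$ be a $\Q_p$-linear form on $\End(V)$ with $\ell(\Theta)\neq0$. For $j$ large, $\psi(g)=p^{-j}\ell(\rho(g)-1)$ defines a character $G_L\to\Q_p/\Z_p$ killed by $p^a$. By Kummer theory there is $\xi$ with $g(\xi)/\xi=\zeta_{p^a}^{p^a\psi(g)}$. Then $(g-1)\dlog\xi$ is the class of $\psi(g)$ in $\Omega$. By \eqref{cobound}, $\dlog\xi-p^{-j}\ell(\Theta')$ is therefore fixed by $G_L$. Since $j-a$ goes to infinity, Lemma \ref{invariants} gives, for $j$ large,
$$\ord(\dlog\xi)=j-v(\ell(\Theta))-\delta .$$
Now let $x>a+c$. By Lemma \ref{kummer} and \eqref{shift}, $\psi$ is trivial on $G^x$ if and only if $x>j-\partial_K-v(\ell(\Theta))$.

To conclude, let $\ell$ run through a basis of the dual of the lattice $\Hom(\Lambda,\Lambda')$. Since $\Theta\neq0$, this basis can be chosen so that none of its elements vanishes on $\Theta$.
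\end{proof}

\section{Ramification formula and bounds}

We now combine the previous results. If $\Theta=0$, then $V$ is unramified and all statements are clear. So we assume $\Theta\neq0$.

\subsection{Proof of Theorem \ref{A}}

Let us write $\alpha\sim_\nu\alpha'$ for $\max(\alpha,\nu)=\max(\alpha',\nu)$. We first prove that
\begin{equation}\label{formula}
m(T)\sim_\nu\sigma(\Lambda,\Lambda')
\end{equation}
for $\nu=c_\eps+n-1$.

Let $\Lambda_1$ and $T_j$ be as in \S2.3. By Proposition \ref{period}, $\max(m(T_j)-j+1,c_\eps)$ does not depend on $j$. By Proposition \ref{high}, it equals $\max(\sigma(\Lambda,\Lambda_1),c_\eps)$ for $j$ large. This proves \eqref{formula} when $\Lambda'=p^{n-1}\Lambda_1$. Taking $\Lambda_1=\Lambda$ and $j=1$, we also get
\begin{equation}\label{theta}
\sigma(\Lambda,\Lambda)\leq c_\eps .
\end{equation}

In general, define $\Lambda_1$ by $p^{n-1}\Lambda_1=\Lambda'\cap p^{n-1}\Lambda$. Then
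\begin{align*}
m(T_n)&=\max\big(m(T),\,m(\Lambda/p^{n-1}\Lambda)\big),\\
\sigma(\Lambda,p^{n-1}\Lambda_1)&=\max\big(\sigma(\Lambda,\Lambda'),\,\sigma(\Lambda,\Lambda)+n-1\big).
\end{align*}
The second argument of each maximum is at most $c_\eps+n-1$, by \eqref{bound} and \eqref{theta}. So \eqref{formula} follows.

The threshold independent of $n$ comes from the next lemma, applied with $\nu=c_\eps+2$. Its proof makes effective the argument on abelian layers of \cite{Se1}.

\begin{lemma}\label{uniform}
If $p$ is odd and $\nu\geq m(\Lambda/p^2\Lambda)$, then $m(T)\sim_{\nu+\frac1{p-2}}\sigma(\Lambda,\Lambda')$.
\end{lemma}

\begin{proof}
Put $M=\Hom(\Lambda,\Lambda')$ and $\sigma=\sigma(\Lambda,\Lambda')$. For $j\in\Z$, let $a_j$ be the infimum of the $x>\nu$ such that $\rho(G^x)\subset1+p^jM$, and put $\Delta_j=a_j-a_{j-1}$. Then $a_j=\nu$ for $j\ll0$, $a_0=\max(m(T),\nu)$, and $a_j=\sigma+j$ for $j\gg0$.

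Let $x_0>a_{j-1}$. As $G^{x_0}$ acts trivially on $\Lambda/p^2\Lambda$, the map $g\mapsto\rho(g)-1$ is a homomorphism $G^{x_0}\to p^{j-1}M/p^{j+1}M$. By continuity it extends to an open subgroup $G_L\supset G^{x_0}$. Call its image $\Gamma$, and put $\kappa=\partial_L-\partial_K<x_0$. For $x\geq x_0$, \eqref{shift} shows that $x>a_{j+1}$ if and only if $\Gamma^{x-\kappa}=1$, and that $x>a_j$ if and only if $(\Gamma^{x-\kappa})^p=1$. We apply \eqref{cft} and let $x_0$ tend to $a_{j-1}$. This gives
\begin{equation}\label{growth}
\Delta_{j+1}\geq\min\big((p-1)\Delta_j,1\big),\qquad a_{j+1}\leq\max(a_j,a_{j-1}+\delta)+1 .
\end{equation}

Let $i$ be the least index with $\Delta_i\geq\delta$. By \eqref{growth}, $\Delta_j=1$ for $j>i$, so $a_j=\sigma+j$ for $j\geq i$. If $i\leq0$, we are done.

For $j<i$, \eqref{growth} gives $\Delta_j<\delta^{i-j}$. Since $\delta+\delta^2+\cdots=\frac1{p-2}$, both $a_{i-1}$ and $a_{i-2}+\delta$ are less than $\nu+\frac1{p-2}$. By \eqref{growth}, so is $a_i-1=\sigma+i-1$. If $i\geq1$, both $a_0$ and $\sigma$ are therefore less than $\nu+\frac1{p-2}$.
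\end{proof}

It remains to describe the fixed vectors. Let $x$ be as in the theorem, let $t\in\Lambda$, and put $\Lambda''=\Lambda'+\Z_p[G]t$. As $G^x$ is normal, it fixes the class of $t$ if and only if $x>m(\Lambda''/\Lambda')$. By what precedes, this is equivalent to $x>\sigma(\Lambda'',\Lambda')$. Now $v_{\Lambda'}(\Theta gt)=v_{\Lambda'}(\Theta t)$ for $g\in G$, and $\sigma(\Lambda',\Lambda')<x$ by \eqref{theta} applied to $\Lambda'$. So the condition is $v_{\Lambda'}(\Theta t)>-x-\partial_K$. \qed

\begin{remark}
For $T=\Lambda/p^n\Lambda$ and $p$ odd, \eqref{formula} holds with $\nu=c_\eps+1+\frac1{p-2}$. Indeed, if $m(\Lambda/p\Lambda)>c_\eps$, then $m(T)=\sigma(\Lambda,p^n\Lambda)$ for all $n$. Otherwise $m(\Lambda/p^2\Lambda)\leq c_\eps+1$, and Lemma \ref{uniform} applies.
\end{remark}

\subsection{Proof of the bounds of Theorem \ref{B}}

Let $\Gamma=\gal(L/K)$. By \cite[Chap.~IV]{Ser},
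\begin{equation}\label{different}
v_K(\D_{L/K})=1-\frac1{|\Gamma|}+e\int_0^\infty\Big(1-\frac1{|\Gamma^x|}\Big)dx\ <\ 1+e\,m(T).
\end{equation}
So \eqref{bound} gives (3) and the first assertion of (1).

From now on $\eps=0$. Put
$$\lambda_n=p^{n-1}\big(pr\delta-\tfrac1e\big),\qquad x_n=h(\lambda_n).$$
By Proposition \ref{charp} with $\Lambda_1=p\Lambda$, the group $G^x\cap G_\infty$ acts trivially on $T$ for $x>x_n$.

Assume $r\neq p^s$. Then $p^{s+1}\delta<\lambda_1<p^{s+2}\delta$, so
$$x_n=c+n-\frac1{ep^{s+1}}>s+n+\delta .$$
As $c+n<s+n+1+\delta$, no number $j+\delta$ with $j\in\Z$ lies in $(x_n,c+n]$. Lemma \ref{exception} gives $m(T)\leq x_n$. This proves (1) and (2).

Assume $r=p^s$. Then $p^s\delta\leq\lambda_1<p^{s+1}\delta$, so
$$x_n=c+n-\frac1{ep^s},\qquad c+n=s+n+\delta .$$
Let $x_n<x\leq c+n$, and let $x'$ be slightly larger than $c+n$. The group $G^{x'}(G^x\cap G_\infty)$ acts trivially on $T$. By \eqref{orbit} it equals $G^x\cap G_{s+n}$, which has index $p$ in $G^x$. Hence $|\Gamma^x|\leq p$, and \eqref{different} gives
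$$v_K(\D_{L/K})<1+ex_n+\Big(1-\frac1p\Big)\frac1{p^s}=1+e(n+c)-\frac1{p^{s+1}} .$$
This proves (2). \qed

\section{Some examples and a question about sharpness}

In this last section we prove the optimality assertions of Theorem \ref{B} and Remark \ref{range}. We take $\eps=0$.

Recall that a representation is \emph{ordinary} if it has a stable decreasing filtration such that inertia acts on the $i$-th graded piece by $\chi^i$. Ordinary representations are semi-stable \cite{PR}. The examples of \S\S5.1--5.2 are ordinary with weights in $\{-r,\ldots,0\}$. Their duals have weights in $\{0,\ldots,r\}$, and have the same splitting fields modulo $p^n$.

\subsection{Lattices with large ramification at $x_n$}

The following construction is modelled on the polylogarithmic extensions of Soul\'e and Deligne. It makes sense for any perfect $k$.

Put $\mathcal W=W(C^\flat)/W(\gm)$. Since $\varphi-1$ is bijective on $W(\gm)$, it is surjective on $\mathcal W$, with kernel $\Z_p$. Let $q=[(\zeta_{p^j})_j]$. Then $q-1\in W(\gm)$, and $v(\bar q-1)=p\delta$. For a finite field $\F\subset R$, put $\mathbf A=W(\F)[[q-1]]$ and
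$$\mathcal P_\F=\bigoplus_{i=0,1}u^i(q-1)^{-r}\mathbf A\,\big/\,u^i(q-1)\mathbf A .$$
This is a finite free $\Z_p$-module. The group $G$ acts on it, because $g(q)=q^{\chi(g)}$ and $g(u)\in uq^{\Z_p}$. The sum of the two components defines an equivariant map $\mathcal P_\F\to\mathcal W$. Pulling back $\varphi-1$ along this map, we get an extension
$$0\to\Z_p\to\Lambda_\F\to\mathcal P_\F\to0 .$$

Filter $\Lambda_\F$ by the order $j$ of the pole at $q=1$. Inertia acts on the $j$-th graded piece by $\chi^{-j}$. For $j=0$ this holds because the elements without pole map into $W(\bar k)\subset\mathcal W$, on which $\varphi-1$ is surjective. So $\Lambda_\F[1/p]$ is ordinary. We may now assume again that $k$ is algebraically closed.

\begin{prop}\label{large}
As $\F$ grows, the order of the image of $H^{\lambda_n}$ in ${\rm Aut}(\Lambda_\F/p^n)$ is unbounded. The same is thus true of $G^{x_n}$.
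\end{prop}

\begin{proof}
We use \S\ref{discs} with $\lambda=\lambda_n$. If the orders are bounded, there is a finite Galois extension $N/F$ such that $H^\lambda\cap G_N$ acts trivially on every $\Lambda_\F/p^n$. Since $F^{\rm sep}$ is dense in $C^\flat$, we may also assume that $(q-1)^{-r}$ is congruent modulo $W_n(\gm)$ to some $a\in W_n(N)$.

Let $a'$ be $a$ or $ua$, and let $\alpha\in\bar\F_p$. Choose $\xi\in W_n(F^{\rm sep})$ with $\varphi(\xi)-\xi=[\alpha]a'$. Its class in $\mathcal W/p^n$ comes from some $\Lambda_\F$. So for $g\in H^\lambda\cap G_N$, we have $g\xi-\xi\in W_n(\gm)\cap\Z/p^n\Z=0$. Hence $S_{N'}=S_N$ for the Galois closure $N'$ of $N(\xi)$ over $F$. As constants lie in the image of $\varphi-1$, the element $\theta=\iota(a')-a'$ satisfies
\begin{equation}\label{allalpha}
[\alpha]\theta\in(\varphi-1)W_n(S_N)\qquad\text{for all }\alpha\in\bar\F_p .
\end{equation}
It also vanishes at the base point.

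We claim that any $\theta$ with these two properties is small. Write $\bar\theta=\sum_{i>0}c_iZ_1^i$, where $Z_1$ is a coordinate of valuation $0$ on the disc, vanishing at the base point. Fix $i$. The finite sum $\sum_{j\in\Z}(c_{ip^j})^{1/p^j}\in C^\flat/\gm$ is additive in $\bar\theta$, and it vanishes on $(\varphi-1)S_N$. Apply this to all the $\alpha\bar\theta$. The maps $\alpha\mapsto\alpha^{1/p^j}$ are linearly independent, so $c_i\in\gm$. Thus $[\bar\theta]$ is small. Then $(\theta-[\bar\theta])/p$ has the same two properties with $n-1$ in place of $n$, and the claim follows by induction.

It follows that
$$ua\eta=\big(\iota(ua)-ua\big)-\iota(u)\big(\iota(a)-a\big)$$
is small. But by \eqref{eta}, its last Witt component is congruent to $(\bar u\bar a)^{p^{n-1}}y$ modulo $y^2$. This term has valuation $p^{n-1}(\frac1e-pr\delta)+\lambda_n=0$, a contradiction.
\end{proof}

\subsection{Optimality of the constants}

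If $r\neq p^s$, Proposition \ref{large} shows that the bound (1) of Theorem \ref{B} is attained. With \eqref{different}, it also shows that the bound (2) is approached as $\F$ grows.

Assume $r=p^s$. The group $G$ acts by affine maps on $G/G_\infty\simeq\Z_p$. Let $\Lambda_0$ be the module of polynomials of degree $\leq r$ that map $\Z_p$ to $\Z_p$. The filtration by degree shows that $\Lambda_0[1/p]$ is ordinary. If $g$ acts trivially on $\Lambda_0/p$, then $p$ divides $\binom{g(0)}j$ for $1\leq j\leq p^s$. So $p^{s+1}$ divides $g(0)$, that is $g\in G_{s+1}$. By \eqref{orbit}, $m(\Lambda_0/p)\geq s+1+\delta=c+1$. Proposition \ref{period} then gives $m(\Lambda_0/p^n)=c+n$, so (1) is attained. By \eqref{different}, the modules $(\Lambda_0\oplus\Lambda_\F)/p^n$ approach the bound (2). This ends the proof of Theorem \ref{B}.

We turn to the threshold of Theorem \ref{A}. Take a lattice $\Lambda$ attaining (1) for $n=1$. By that theorem, $\sigma(\Lambda,\Lambda)=m(\Lambda/p\Lambda)-1$. This equals $c$ if $r=p^s$, and $c-1/(ep^{s+1})$ otherwise. The pair $\Lambda\oplus p\Z_p\subset\Lambda\oplus\Z_p$ has this same value of $\sigma$, while its quotient is the trivial module $\F_p$. This proves the assertions of Remark \ref{range} for $n=1$.

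\subsection{The threshold depends on $n$}

\begin{prop}\label{counter}
Let $r=1$ and $e=(p+2)(p-1)^2$. There are lattices $\Lambda'\subset\Lambda$ in a crystalline representation with weights in $\{0,1\}$ such that $p^2$ kills $T=\Lambda/\Lambda'$ and
$$m(T)<c<\sigma(\Lambda,\Lambda').$$
\end{prop}

\begin{proof}
Here $c=\delta$. Let $L/K$ be cyclic of degree $p$, with break $p+1$ in the numbering of \cite{Ser}. Two distinct conjugates of $\pi_L$ differ by an element of valuation $\varrho=\frac{p+2}{pe}$, and
$$v(\D_{L/K})=(p-1)\varrho=\delta/p=v(\zeta_{p^2}-1).$$
By Lagrange interpolation, every function $\gal(L/K)\to\mu_{p^2}$ is then of the form $g\mapsto Q(g\pi_L)$ with $Q\in\O_{\bar K}[Z]$. So all $\bar K$-points of the Weil restriction ${\rm Res}_{\O_L/\O_K}\mu_{p^2}$ are integral, and the closure $\mathcal H$ of its generic fiber is a finite flat group scheme.

Let $\mathcal G$ be the Cartier dual of $\mathcal H$. Its module of points is $T=(\Z/p^2\Z)[\gal(L/K)]$, so $m(T)=(p+1)/e<\delta$. By Raynaud's theorem \cite[3.1.1]{BBM}, $\mathcal G$ embeds in a $p$-divisible group. Let $\Lambda'$ be the Tate module of the latter, and write $T=\Lambda/\Lambda'$.

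The canonical map $\mathcal H_{\O_L}\to\mu_{p^2}$ is a point of $\mathcal G(\O_L)$, which we lift to $t\in\Lambda$. Let $Q$ be the Lagrange polynomial with value $\zeta_{p^2}$ at one conjugate of $\pi_L$ other than $\pi_L$, and value $1$ at all the others. It defines a character of $\mathcal G$ over $\O_{\bar K}$, which is induced by some $\ell\in\Hom(\Lambda',\Z_p)$. The logarithmic differential of this character, pulled back by our point, is
$$\omega=Q'(\pi_L)\,d\pi_L\in\Omega_{\O_{\bar K}/\O_K}\simeq C/\{v\geq-\delta-v(\D_{K/K_0})\}.$$
Since $v(Q'(\pi_L))=\delta/p-\varrho$, the annihilator of $\omega$ has valuation $\varrho$.

In Fontaine's construction of the Hodge--Tate decomposition of a $p$-divisible group \cite[\S5]{Fo1}, this pairing between points and characters defines the projection onto the summand of weight $1$, which is $\Theta$. In other words, $\omega$ is the class of $\ell(\Theta t)$. Hence $v(\ell(\Theta t))=-\delta-v(\D_{K/K_0})-\varrho$, and
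$$\sigma(\Lambda,\Lambda')\geq\delta+\varrho-\tfrac1e>\delta .$$
This proves the proposition.
\end{proof}

\begin{question}
What is the least number $\nu$, depending only on $p$ and $r$, such that \eqref{formula} holds for all $K$ and all $n$?
\end{question}

For odd $p$, we have shown that $c\leq\nu\leq c+2+\frac1{p-2}$, and that $\nu>c$ when $r=1$.

\end{document}
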